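# Edgeworth expansions of all orders for products of random matrices under optimal moment conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G_n$ be a strongly irreducible and proximal product of i.i.d. matrices in $\mathrm{GL}_d(\mathbb R)$ with a moment of order $p\ge2$. We prove an Edgeworth expansion with error $o(n^{-(p-2)/2})$ for the logarithm of any coefficient, any norm, the trace and the spectral radius of $G_n$. Hölder target functions are allowed, and no Cramér or Diophantine condition is assumed. The expansion also holds locally, down to intervals of length $e^{-c\sqrt n}$. In particular, a third moment gives the first-order expansion and the Berry–Esseen bound for the coefficients, which answers a question of Xiao, Grama and Liu. A second moment gives the local limit theorem.

## 1. Introduction

Let $d\ge2$, let $g_1,g_2,\dots$ be independent with law $\mu$ on $\mathrm{GL}_d(\mathbb R)$, and put $G_n=g_n\cdots g_1$. We assume throughout that the semigroup generated by $\operatorname{supp}\mu$ is strongly irreducible and contains a proximal element.

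Put $\ell(g)=\log\max(\|g\|,\|g^{-1}\|)$. We say that $\mu$ has a *moment of order $p$* if $\mathbb E\,\ell(g_1)^p<\infty$, and an *exponential moment* if $\mathbb E\,e^{c\ell(g_1)}<\infty$ for some $c>0$.

The letters $x,u$ denote nonzero columns and $y,w$ nonzero rows, so $yG_nx$ is a coefficient. Functions on projective space are viewed as functions of $x$. We put $\operatorname{dist}(x,x')=\|x\wedge x'\|/(\|x\|\|x'\|)$, and likewise for rows. The corresponding $\gamma$-Hölder norm is $\|\varphi\|_\gamma$. We write $\lambda_1$ for the top Lyapunov exponent, $\sigma^2$ for the asymptotic variance and $\nu$ for the stationary measure. The standard normal density and distribution function are $\mathfrak n$ and $\Phi$.

### Previous results

**Exponential moment.** The Berry–Esseen and local limit theorems for $\log\|G_nx\|$ go back to Le Page [LP]. For the coefficients, see Dinh–Kaufmann–Wu [DKW1]. Xiao–Grama–Liu [XGL] proved a first-order Edgeworth expansion for $\log|yG_nx|$ with a Hölder target. They asked how to relax the exponential moment in this expansion and in the Berry–Esseen bound. Fernando–Pène [FP] obtained higher-order expansions for the norm cocycle, using Li's high-frequency estimate [Li] for split semisimple groups. Grama–Quint–Xiao [GQX] proved the local limit theorem for arbitrary matrix norms, without proximality.

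**Polynomial moments, norms.** Benoist–Quint [BQ] proved the central limit theorem for $p=2$. Cuny–Dedecker–Merlevède–Peligrad [CDMP1] obtained the rate $n^{-1/2}$ for $p=4$. Recently Cai–Shao–Xiao–Zhang [CSXZ] obtained the rate $O(n^{-(p-2)/2})$ for $2<p\le3$, for $\log\|G_nx\|$ and $\log\|G_n\|$.

**Polynomial moments, coefficients and spectral radius.** The rate $n^{-(p-1)/(2p)}$ for $p\ge3$ is in [CDMP2]. Péneau [Pe] proved the strong law for $p=1$. For $\mathrm{SL}_2(\mathbb C)$, Dinh–Kaufmann–Wu [DKW2] proved the local limit theorem for the norm cocycle when $p=2$, and the Berry–Esseen and local limit theorems for the coefficients when $p=3$.

To our knowledge, the following were unknown under any polynomial moment in the present generality: an Edgeworth expansion, a local limit theorem, and the rate $n^{-1/2}$ for the coefficients or the spectral radius.

### Results

Call a function $q$ on $d\times d$ matrices a *gauge* if it is either the spectral radius $\rho$, or a seminorm with $\max_{\|B\|=1}q(B)=1$. Up to scaling, this includes $|yBx|$, $\|Bx\|$, $|\operatorname{tr}B|$ and every matrix norm.

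Given $r\ge2$ and numbers $h_0,\dots,h_{r-2},\kappa_3,\dots,\kappa_r$, define polynomials $Q_j$ by

$$\Big(\sum_{j=0}^{r-2}\frac{h_j(\xi z)^j}{\sigma^jj!}\Big)\exp\Big(\sum_{j=3}^r\frac{\kappa_j\xi^jz^{j-2}}{\sigma^jj!}\Big)=\sum_{j\ge0}Q_j(\xi)z^j. \tag{1}$$

The associated Edgeworth density is

$$E_n(a)=\sum_{j=0}^{r-2}n^{-j/2}\,Q_j\Big(-\frac{d}{da}\Big)\mathfrak n(a).$$

**Theorem.** Suppose $\mu$ has a moment of real order $p\ge2$. Let $r=\lfloor p\rfloor$ and $\gamma\in(0,1]$. There are constants $C,c>0$, a sequence $\delta_n\to0$ and reals $\kappa_3,\dots,\kappa_r$, depending only on $\mu,p,\gamma$, with the following property.

For every gauge $q$, every $x$ and every $\gamma$-Hölder $\varphi$, there are numbers $h_0=\nu(\varphi),h_1,\dots,h_{r-2}$, bounded by $C\|\varphi\|_\gamma$, such that for all $n\ge1$ and all intervals $I\subset\mathbb R$, bounded or not,

$$\left|\mathbb E\Big[\varphi(G_nx)\,\mathbf 1_I\Big(\frac{\log q(G_n)-n\lambda_1}{\sigma\sqrt n}\Big)\Big]-\int_IE_n\right|\le\|\varphi\|_\gamma\Big(\frac{\delta_n\min(1,|I|)}{n^{(p-2)/2}}+Ce^{-c\sqrt n}\Big).$$

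The event $q(G_n)=0$ has exponentially small probability (Proposition 5), so it does not matter how it is counted.

**Corollary.** Put $\mathcal F_n(a)=\mathbb E[\varphi(G_nx);\ \log q(G_n)\le n\lambda_1+a\sigma\sqrt n]$. The following hold uniformly in $q$, $x$, $a\in\mathbb R$ and $\|\varphi\|_\gamma\le1$.

1. If $p=3$, then
$$\mathcal F_n(a)=\nu(\varphi)\Big[\Phi(a)+\frac{\kappa_3(1-a^2)}{6\sigma^3\sqrt n}\mathfrak n(a)\Big]-\frac{h_1}{\sigma\sqrt n}\mathfrak n(a)+o(n^{-1/2}).$$
In particular $\mathcal F_n=\nu(\varphi)\Phi+O(n^{-1/2})$. If $p=4$, the error in the expansion is $O(1/n)$.

2. If $2\le p<3$, then $\mathcal F_n=\nu(\varphi)\Phi+o(n^{-(p-2)/2})$.

3. If $p=2$, then uniformly for $e^{-c\sqrt n/2}\le b\le1$,
$$\frac{\sigma\sqrt n}{b}\,\mathbb E\big[\varphi(G_nx);\ \log q(G_n)-n\lambda_1\in[a,a+b]\big]=\nu(\varphi)\,\mathfrak n\Big(\frac a{\sigma\sqrt n}\Big)+o(1).$$

Section 7 shows that for the coefficients $h_1$ is the constant found in [XGL]. So part 1 is their expansion, with the exponential moment replaced by a third moment. Section 7 also shows that the moment exponent is sharp. We do not treat the moderate deviation results of [XGL], or the non-proximal case.

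### Method

We first prove that cross-ratios contract exponentially, with no moment assumption. Moment-free exponential contraction of directions is due to Péneau [Pe], who built on Gouëzel's pivoting technique [Go]. Our proof replaces pivots by a quadratic recursion, and it is uniform near $\mu$.

This uniformity lets us build a metric on projective space for which the transfer operators have a spectral gap and as many derivatives as $\mu$ has moments. The Nagaev–Guivarc'h–Le Page method then applies. At high frequencies we use a frequency-dependent norm and non-integrability, in the spirit of Dolgopyat [Do].

### Facts used

The transposed measure satisfies the same hypotheses as $\mu$, so the first three facts apply to rows as well.

- **(F1)** ([GR]; [BL, Ch. III].) With no moment assumption, the stationary measure $\nu$ is unique and gives no mass to hyperplanes. There is a random line of law $\nu$ which is almost surely the range of every limit point of $g_1\cdots g_n/\|g_1\cdots g_n\|$.
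- **(F2)** (Same sources.) With a first moment, $n^{-1}\mathbb E\log\|G_nx\|\to\lambda_1$ uniformly in unit $x$, and $\lim n^{-1}\mathbb E\log\|\wedge^2G_n\|<2\lambda_1$.
- **(F3)** ([BQ].) With a second moment, $(\log\|G_nx\|-n\lambda_1)/\sqrt n$ converges in law to $N(0,\sigma^2)$, and $\sigma>0$.
- **(F4)** (Selberg; see [Va].) For a bounded interval $I$ and $T>0$, there are continuous integrable functions $S^-\le\mathbf 1_I\le S^+$ with $\int|S^\pm-\mathbf 1_I|\le2\pi/T$, whose Fourier transforms vanish outside $[-T,T]$.

Constants $C,c>0$ and $\theta\in(0,1)$ may change from line to line. They never depend on $n,k,t,q,\varphi$ or on the fixed vectors and matrices in a statement. We put $\psi(g,x)=\log(\|gx\|/\|x\|)$ and $L_n=\sum_{j\le n}\ell(g_j)$.

## 2. Contraction of cross-ratios

No moment is needed in this section. By the singular value decomposition, write an invertible matrix as $s=\|s\|(a_sb_s+N_s)$. Here $a_s$ is a unit column, $b_s$ is a unit row, and
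$$\|N_s\|=\operatorname{gap}(s):=\|\wedge^2s\|/\|s\|^2.$$

**Lemma 1.** There are $\varepsilon\in(0,1)$, $m\ge1$ and $\eta>0$ with the following property. Put $\varepsilon_1=\varepsilon^2/2$ and $\varepsilon_2=\varepsilon^4/(128d^4)$. If a probability $\mu'$ is within $\eta$ of $\mu$ in total variation and $s\sim\mu'^{*m}$, then for all unit $x,y$ each of the events
$$\operatorname{gap}(s)>\varepsilon_2,\qquad|ya_s|<\varepsilon,\qquad|b_sx|<\varepsilon$$
has probability at most $1/200$.

*Proof.* First take $\mu'=\mu$ and let $m\to\infty$. By (F1), $\operatorname{gap}(s)\to0$ in probability and the direction of $a_s$ converges in law to $\nu$. By compactness and (F1), $\sup_{\|y\|=1}\nu\{x:|yx|\le2\varepsilon\|x\|\}\le1/400$ for small $\varepsilon$. The same statements hold for $b_s$ by transposition.

Weak convergence is uniform on bounded equi-Lipschitz families. Hence all three probabilities are at most $1/300$ for large $m$, uniformly in $x,y$. Take $\eta=1/(600m)$. ∎

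We call such $\mu'$ *admissible*. Outside the three events, $|ysx|\ge(\varepsilon^2-\varepsilon_2)\|s\|\ge\varepsilon_1\|s\|$. Condition on all but the last, or all but the first, $m$ factors of $G_n$. This gives, for $n\ge m$,

$$\mathbb P\big(|yG_nx|<\varepsilon_1\|y\|\|G_nx\|\big)\le\tfrac1{64},\qquad\mathbb P\big(|yG_nx|<\varepsilon_1\|yG_n\|\|x\|\big)\le\tfrac1{64}.\tag2$$

Let $S$ be a product of $k$ independent matrices with an admissible law. Cut it into $j=\lfloor k/m\rfloor$ blocks $s_j,\dots,s_1$ of length $m$, leaving any remaining factors on the right. For each $i$, write $S=S_i^+s_iS_i^-$. Call $i$ *good for* $(y,x)$ if
$$\operatorname{gap}(s_i)\le\varepsilon_2\quad\text{and}\quad|ySx|\ge\varepsilon_1\|yS_i^+\|\,\|s_i\|\,\|S_i^-x\|.$$

**Lemma 2.** For any pairs $(y,x)$ and $(y',x')$, the probability that no index is good for both is at most $2\cdot4^{-j}$.

*Proof.* Say that $i$ fails on the right if $\operatorname{gap}(s_i)>\varepsilon_2$, or if $|b_{s_i}X|<\varepsilon\|X\|$ for some $X\in\{S_i^-x,S_i^-x'\}$. Given the factors to the right of $s_i$, this has probability at most $3/200<1/64$. A union bound over sets of indices shows that at least $j/2$ indices fail on the right with probability at most $2^j64^{-j/2}=4^{-j}$.

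Say that $i$ fails on the left if $|Ya_{s_i}|<\varepsilon\|Y\|$ for some $Y\in\{yS_i^+,y'S_i^+\}$. Revealing the factors from the left gives the same bound. An index that fails on neither side is good for both pairs. ∎

Define the cross-ratio and its truncated deviation from $1$ by
$$[y,y';x,x']=\frac{(yx)(y'x')}{(yx')(y'x)}=1+\frac{\langle y\wedge y',x\wedge x'\rangle}{(yx')(y'x)},$$
$$R(y,y';x,x')=\min\big(1,\,|[y,y';x,x']-1|\big).$$
We set $R=1$ if the denominator vanishes. Note that $R(yg,y'g;x,x')=R(y,y';gx,gx')$.

**Proposition 3.** If $\mu'$ is admissible and $S\sim\mu'^{*k}$, then for all $y,y',x,x'$,
$$\mathbb E\,R(y,y';Sx,Sx')\le8\cdot2^{-k/m}.$$

*Proof.* Let $R_j$ be the supremum of the left side over $y,y',x,x'$ when $k=jm$. For unit $x,x'$ we have $|x_ax'_b-x'_ax_b|\le R(e_a^{\mathsf T},e_b^{\mathsf T};x,x')$, and similarly for rows. Summing over $a<b$ gives
$$\mathbb E\operatorname{dist}(S_i^-x,S_i^-x')\le d^2R_{i-1},\qquad\mathbb E\operatorname{dist}(yS_i^+,y'S_i^+)\le d^2R_{j-i}.$$

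If $i$ is good for $(y,x')$ and $(y',x)$, the wedge formula gives
$$R(y,y';Sx,Sx')\le\varepsilon_2\varepsilon_1^{-2}\operatorname{dist}(yS_i^+,y'S_i^+)\operatorname{dist}(S_i^-x,S_i^-x').$$
So whenever a good index exists, $R$ is at most the sum of the right side over all $i$. For each $i$ the two distances are independent, and $\varepsilon_2\varepsilon_1^{-2}d^4=1/32$. Lemma 2 therefore yields
$$R_j\le2\cdot4^{-j}+\frac1{32}\sum_{i=1}^jR_{i-1}R_{j-i}\qquad(j\ge1).$$

The sums $\Sigma_J=\sum_{j=0}^J2^jR_j$ satisfy $\Sigma_0\le1$ and $\Sigma_J\le3+\Sigma_{J-1}^2/16$. By induction $\Sigma_J\le4$, so $R_j\le4\cdot2^{-j}$. For general $k$, condition on the remaining factors and absorb them into $x,x'$. ∎

For invertible $M$, put
$$u_M=Me_1,\qquad w_M=e_1^{\mathsf T}M/M_{11},\qquad\widehat M=u_Mw_M.$$
If $M_{11}=0$, take $w_M=e_1^{\mathsf T}M$ instead. The matrix $\widehat M$ has rank one.

**Lemma 4.** Let $\mu'$ be admissible, $k\ge1$ and $M\sim\mu'^{*k}$. Let $A$ be a fixed nonzero matrix or row, and $B$ a fixed nonzero matrix or column. With probability at least $1-C\theta^k$,
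$$A\widehat MB\ne0\quad\text{and}\quad\|AMB-A\widehat MB\|\le\theta^k\|A\widehat MB\|.$$
The constants do not depend on $A,B,\mu'$.

*Proof.* Take $\theta=2^{-1/(2m)}$. By Proposition 3 and Markov's inequality, with probability at least $1-8d^2\theta^k$ we have $R(y,e_1^{\mathsf T};Mx,Me_1)\le\theta^k<1$ for every nonzero row $y$ of $A$ and every nonzero column $x$ of $B$.

All four factors of this cross-ratio are then nonzero, and it equals $yMx/(y\widehat Mx)$. This proves the inequality entry by entry, and hence in Hilbert–Schmidt norm. That norm dominates the operator norm, with equality in rank one. ∎

In particular, for fixed $A$ and $x$, with probability at least $1-C\theta^k$,

$$\operatorname{dist}(Mx,u_M)\le\theta^k,\qquad\frac{\|AMx\|}{\|Mx\|}=\frac{\|Au_M\|}{\|u_M\|}\,e^{O(\theta^k)}>0.\tag3$$

The next result reduces every gauge to a coefficient.

**Proposition 5.** Let $3k\le n\le6k$. Write $G_n=MKM'$, where $M$ and $M'$ each have $k$ factors. There is a constant $C_0\ge0$ such that, for every gauge $q$, with probability at least $1-C\theta^k$,
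$$q(G_n)=q(u_Mw_{M'})\,|w_MKu_{M'}|\,e^{O(\theta^k)}\quad\text{and}\quad q(G_n)\ge e^{-L_n-C_0}.$$

*Proof.* We may assume that $k$ is large. Put
$$\widetilde G=\widehat MK\widehat{M'}=(w_MKu_{M'})\,u_Mw_{M'}.$$
Fix a nonzero matrix $A$. Cut $K=K_i^+s_iK_i^-$ as above, and set
$$B_i=K_i^-M'AMK_i^+,$$
$$\widetilde B_i=K_i^-\widehat{M'}A\widehat MK_i^+=(w_{M'}Au_M)\,(K_i^-u_{M'})(w_MK_i^+).$$
Then $\operatorname{tr}(s_iB_i)=\operatorname{tr}(AG_n)$ and $\operatorname{tr}(s_i\widetilde B_i)=\operatorname{tr}(A\widetilde G)$.

Apply Lemma 4 to $M$, conditionally on all other factors, and then to $M'$. Take a union bound over the at most $4k$ indices. With probability at least $1-C\theta^k$, for every $i$,
$$\widetilde B_i\ne0,\qquad\|B_i-\widetilde B_i\|\le3\theta^k\|\widetilde B_i\|.$$

Next apply Lemma 2 to $K$, conditionally on $M,M'$. With probability at least $1-C\theta^k$, some $i$ is good for $(w_M,u_{M'})$. For this $i$,
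$$|\operatorname{tr}(s_i\widetilde B_i)|\ge\varepsilon_1\|s_i\|\|\widetilde B_i\|.$$
Combining the last two displays gives

$$|\operatorname{tr}A(G_n-\widetilde G)|\le C\theta^k|\operatorname{tr}A\widetilde G|,\qquad|\operatorname{tr}AG_n|\ge c\|s_i\|\|B_i\|\ge c\|A\|e^{-L_n}.\tag4$$

Suppose $q$ is a seminorm. An Auerbach basis of the quotient by $\ker q$ gives at most $d^2$ nonzero matrices $A_j$ with
$$\max_j|\operatorname{tr}A_jB|\le q(B)\le\sum_j|\operatorname{tr}A_jB|\quad\text{for all }B.$$
The normalization of $q$ forces $\max_j\|A_j\|\ge d^{-3}$. Applying (4) to each $A_j$ gives $q(G_n-\widetilde G)\le C\theta^kq(\widetilde G)$ and the lower bound.

Suppose $q=\rho$, and take $A=\mathrm{Id}$. Then $s_iB_i$ is conjugate to $G_n$, and $\rho(s_i\widetilde B_i)=|\operatorname{tr}\widetilde G|=\rho(\widetilde G)$. We use the Ostrowski–Elsner inequality [Bh, Ch. VIII]:
$$|\rho(X)-\rho(Y)|\le(\|X\|+\|Y\|)^{1-1/d}\|X-Y\|^{1/d}.$$
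It gives $|\rho(G_n)-\rho(\widetilde G)|\le C\theta^{k/d}\|s_i\|\|\widetilde B_i\|\le C\theta^{k/d}\rho(\widetilde G)$. Finally, $\rho(G_n)\ge e^{-L_n}$ always holds. ∎

## 3. An adapted metric and a spectral gap

From now on $\mu$ has a moment of order $p\ge2$. Choose a nondecreasing function $V$ on $[0,\infty)$ such that
$$V(s)\ge(1+s)^p,\qquad V(s)/s^p\to\infty,\qquad\mathbb E\,V(\ell(g_1))<\infty.$$
Write $V_g=V(\ell(g))$. Define a bounded continuous metric on projective space by
$$D_0(x,x')=\operatorname{dist}(x,x')^\gamma+\int V_g\min\big(1,|\psi(g,x)-\psi(g,x')|\big)\,\mu(dg).$$

Apply (3) with $A=g$, to both $x$ and $x'$. Since the constants do not depend on $g$,
$$\int D_0(Mx,Mx')\,\mu'^{*k}(dM)\le C\theta^k$$
for all $x,x',k$ and all admissible $\mu'$.

With this $\theta$, fix $\beta\in(\theta,1)$. Choose $\alpha>0$ so small that the measure $\tilde\mu(dg)=(1+\alpha V_g)\mu(dg)$ has total mass less than $\beta/\theta$ and has an admissible normalization. Then the series
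$$D(x,x')=\sum_{k\ge0}\beta^{-k}\int D_0(Mx,Mx')\,\tilde\mu^{*k}(dM)$$
converges uniformly. It defines a bounded continuous metric $D\ge D_0$, and shifting the index gives

$$\int(1+\alpha V_g)\,D(gx,gx')\,\mu(dg)\le\beta D(x,x').\tag5$$

Let $\mathcal B$ be the Banach space of $D$-Lipschitz functions, with Lipschitz constant $[\varphi]$ and norm $\|\varphi\|_\infty+[\varphi]$. It contains the $\gamma$-Hölder functions, and $\|\varphi\|_{\mathcal B}\le\|\varphi\|_\gamma$. For $t\in\mathbb R$, put
$$P_t\varphi(x)=\int e^{it\psi(g,x)}\varphi(gx)\,\mu(dg),\qquad\langle t\rangle=2+|t|.$$

We have $|e^{ita}-e^{itb}|\le\langle t\rangle\min(1,|a-b|)$. Together with (5) and the cocycle identity for $\psi$, this gives

$$[P_t\varphi]\le\beta[\varphi]+\langle t\rangle\|\varphi\|_\infty,\qquad\mathbb E\big|e^{it\psi(G_k,x)}-e^{it\psi(G_k,x')}\big|\le\frac{\langle t\rangle}{1-\beta}D(x,x').\tag6$$

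**Proposition 6.** There is $t_1>0$ such that, for $|t|\le t_1$,
$$P_t^n=e^{n\Lambda(t)}\Pi_t+O(\theta^n)$$
in operator norm on $\mathcal B$. Here $\Pi_t$ is a rank-one projection, continuous in $t$, with $\Pi_0\varphi=\nu(\varphi)$. The function $\Lambda$ is $C^r$, and
$$\Lambda(t)=\sum_{j=1}^r\kappa_j\frac{(it)^j}{j!}+o(|t|^p),$$
with $\kappa_j$ real, $\kappa_1=\lambda_1$ and $\kappa_2=\sigma^2$.

*Proof.* For $F\in C^1(\mathbb R)$, put
$$\|F\|_V=\sup_s\frac{|F(s)|+|F'(s)|}{V(|s|)},\qquad T_F\varphi(x)=\int F(\psi(g,x))\varphi(gx)\,\mu(dg).$$
Since $|\psi(g,x)|\le\ell(g)$, we have $|F(\psi(g,x))|\le\|F\|_VV_g$ and
$$|F(\psi(g,x))-F(\psi(g,x'))|\le2\|F\|_VV_g\min\big(1,|\psi(g,x)-\psi(g,x')|\big).$$
By (5) and the definition of $D_0$,
$$[T_F\varphi]\le\|F\|_V\big(\alpha^{-1}[\varphi]+2\|\varphi\|_\infty\big).$$
Hence $\|T_F\|_{\mathcal B\to\mathcal B}\le C\|F\|_V$.

Let $F_{j,t}(s)=(is)^je^{its}$ for $0\le j\le r$. For $t,t'\in[-1,1]$ and $h=|t-t'|$,
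$$\|F_{j,t}-F_{j,t'}\|_V\le C\sup_{s\ge0}\frac{(1+s)^r\min(1,h(1+s))}{V(s)}=o(h^{p-r}).$$
Indeed, the quotient is $O(h)$ on bounded sets of $s$, and it is always at most $h^{p-r}(1+s)^p/V(s)$.

So each $t\mapsto T_{F_{j,t}}$ is norm continuous. By Fubini's theorem, for $j<r$ it is a primitive of $t\mapsto T_{F_{j+1,t}}$. Thus $t\mapsto P_t$ is $C^r$, and it equals its Taylor polynomial at $0$ up to $o(|t|^p)$.

By (5), $[P_0^n\varphi]\le\beta^n[\varphi]$. Since $\nu$ is stationary and $D$ is bounded, $\|P_0^n\varphi-\nu(\varphi)\|_{\mathcal B}\le C\beta^n\|\varphi\|_{\mathcal B}$. So $1$ is a simple isolated eigenvalue of $P_0$, and the rest of the spectrum lies in $\{|z|\le\beta\}$. Such an eigenvalue and its projection depend analytically on the operator. Standard perturbation theory now gives the decomposition and the expansion.

The $\kappa_j$ are real because $\Lambda(-t)=\overline{\Lambda(t)}$. Finally, $P_t^n1(x)=\mathbb Ee^{it\psi(G_n,x)}$, so (F3) identifies $\kappa_1$ and $\kappa_2$. ∎

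## 4. High frequencies

We show that a Cramér-type condition holds automatically. The first step says that two contracting directions visit any prescribed scale. Its proof adapts Lorden's overshoot argument [Lo].

**Lemma 7.** There are $m'\ge1$ and $C_1$ with the following property. Let $S_j=s_1\cdots s_j$, where the $s_i$ are independent with law $\mu^{*m'}$. Let $0<\Delta_0\le\operatorname{dist}(y,y')$, and put
$$\tau=\min\{j\ge0:\operatorname{dist}(yS_j,y'S_j)\le\Delta_0\}.$$
With probability at least $1/2$,
$$\tau\le C_1(1+|\log\Delta_0|)\quad\text{and}\quad\operatorname{dist}(yS_\tau,y'S_\tau)\ge\Delta_0/C_1.$$

*Proof.* Put $U_j=-\log\operatorname{dist}(yS_j,y'S_j)\ge0$ and $T=|\log\Delta_0|$. The increments satisfy $|U_j-U_{j-1}|\le\zeta_j:=4\ell(s_j)$. Their conditional means are at least
$$2\inf_{\|y\|=1}\mathbb E\log\|ys_1\|-\mathbb E\log\|\wedge^2s_1\|.$$
By (F2), this is at least $1$ for large $m'$.

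Choose $b>0$ with $\mathbb E(\zeta_1-b)^+\le1/2$. The truncated increments $\min(U_j-U_{j-1},b)$ have conditional mean at least $1/2$. If the process starts at or above $T-z$, where $z\ge0$, their sum up to time $\tau\wedge n$ is at most $z+b$. Optional stopping gives $\mathbb E\tau\le2(z+b)$ for such a start. By the strong Markov property, for any start,
$$\mathbb E\,\#\{j<\tau:U_j\ge T-z\}\le2(z+b).$$

Since $\zeta_{j+1}$ is independent of the past,
$$\mathbb P(U_\tau>T+z_0)\le\sum_j\mathbb P\big(j<\tau,\ U_j>T+z_0-\zeta_{j+1}\big)\le2\,\mathbb E[\zeta_1+b;\ \zeta_1>z_0].$$
This is at most $1/4$ for a large constant $z_0$. Also $\mathbb P(\tau>8(T+b))\le1/4$ by Markov's inequality. ∎

Write $\mathrm e_t(a)=|a|^{it}$ for $a\ne0$, and $\mathrm e_t(0)=0$. In the rest of this section $t_0>0$ is arbitrary, and constants may depend on it.

**Lemma 8.** If $|t|\ge t_0$, $n\ge C\log\langle t\rangle$ and $\operatorname{dist}(y,y')\ge\varepsilon_1$, then
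$$J_n(y,y'):=\sup_x\big|\mathbb E\big[\mathrm e_t(yG_nx)\,\overline{\mathrm e_t(y'G_nx)}\big]\big|\le1-c.$$

*Proof.* The quantity $J_n$ depends only on the directions of $y,y'$. Put $\Delta_0=\varepsilon_1^2/(2\langle t\rangle)$.

We first treat unit rows $y,y'$ at a distance $\Delta\in[\Delta_0/C_1,\Delta_0]$, with $n\ge m$. Let $X,X'$ be independent copies of $G_nx/\|G_nx\|$, and put $w=(yX)y'-(y'X)y$. By (2), with probability at least $59/64$,
$$|yX|,\ |y'X|,\ |yX'|,\ |y'X'|\ge\varepsilon_1\quad\text{and}\quad|wX'|\ge\varepsilon_1\|w\|.$$

We have $\|w\|\ge\|y\wedge w\|=|yX|\Delta$ and $wX'=\langle y\wedge y',X\wedge X'\rangle$. So on this event
$$\varepsilon_1^2\Delta\le\big|[y,y';X,X']-1\big|\le\frac{\Delta}{\varepsilon_1^2}\le\frac1{2\langle t\rangle}.$$
It follows that $c\le|t\log[y,y';X,X']|\le1$.

The squared modulus of the expectation defining $J_n$ is
$$\mathbb E\operatorname{Re}\big[\mathrm e_t(yX)\,\mathrm e_t(y'X')\,\overline{\mathrm e_t(yX')\,\mathrm e_t(y'X)}\big].$$
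The integrand is at most $1$. On the event above it equals $\cos(t\log[y,y';X,X'])$. Hence $J_n(y,y')\le1-c$ for such pairs.

Now let $\operatorname{dist}(y,y')\ge\varepsilon_1$. Reveal the factors of $G_n$ from the left and apply Lemma 7. Suppose $n\ge m+m'C_1(1+|\log\Delta_0|)$. With probability at least $1/2$, we stop at a pair of the kind just treated, with at least $m$ factors unrevealed. Conditioning at the stopping time gives $J_n(y,y')\le1-c/2$. ∎

Define the norm
$$\|\varphi\|_{(t)}=\max\Big(\|\varphi\|_\infty,\ \frac{(1-\beta)[\varphi]}{4\langle t\rangle}\Big).$$
By (6), $\|P_t\|_{(t)}\le1$.

**Proposition 9.** For $|t|\ge t_0$ and all $n$, we have $\|P_t^n\|_{(t)}\le C\exp(-cn/\log\langle t\rangle)$.

*Proof.* Let $\|\varphi\|_{(t)}\le1$ and $\|x\|=1$. Let $k=\lceil C_2\log\langle t\rangle\rceil$, with $C_2$ large. Write $G_{2k}=MM'$, with $k$ factors in each of $M$ and $M'$.

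By (5), $\mathbb E|\varphi(MM'x)-\varphi(u_M)|\le C\langle t\rangle\beta^k$. Together with Lemma 4, this gives
$$P_t^{2k}\varphi(x)=\mathbb E\big[\varphi(u_M)\,\mathrm e_t(\|u_M\|)\,\mathrm e_t(w_MM'x)\big]+O(\langle t\rangle\theta^k).$$
Apply the Cauchy–Schwarz inequality in $M'$. The squared modulus of the main term is at most $\mathbb E\,J_k(w_M,w_{M''})$, where $M''$ is an independent copy of $M$.

Given $M''$, choose a unit column $u$ with $w_{M''}u=0$. Then
$$\operatorname{dist}(w_M,w_{M''})\ge|e_1^{\mathsf T}Mu|/\|e_1^{\mathsf T}M\|.$$
By (2), this is at least $\varepsilon_1$ with probability at least $63/64$. Lemma 8 then bounds the main term by $1-c$, with $c$ independent of $C_2$. For $C_2$ large enough, $\|P_t^{2k}\varphi\|_\infty\le1-c/2$.

Iterating (6) shows that the second entry in $\|P_t^{2k}\varphi\|_{(t)}$ is at most $\beta^{2k}+1/4\le1/2$. Hence $\|P_t^{2k}\|_{(t)}\le1-c/2$. Iterate this and use $\|P_t\|_{(t)}\le1$. ∎

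## 5. The characteristic function of a gauge

Fix $q$, $x$ and $\varphi$ with $\|\varphi\|_\gamma\le1$. Put
$$Z_n=\max\big(\log q(G_n),\,-L_n-C_0\big),\qquad\chi_n(t)=\mathbb E\big[\varphi(G_nx)e^{itZ_n}\big].$$
Since $q(G_n)\le\|G_n\|$, we have $|Z_n|\le L_n+C_0$. Together with Proposition 5, this gives

$$\mathbb E|Z_n|^p\le Cn^p,\qquad\mathbb P\big(Z_n\ne\log q(G_n)\big)\le C\theta^n.\tag7$$

**Proposition 10.** For every sufficiently small $t_0>0$, there is a function $H$ on $[-t_0,t_0]$ with $\|H\|_{C^{r-1}}\le C$ and $H(0)=\nu(\varphi)$ such that

$$\chi_n(t)=e^{n\Lambda(t)}H(t)+O(\theta^n)\qquad(|t|\le t_0),\tag8$$

$$|\chi_n(t)|\le Ce^{-cn/\log\langle t\rangle}+C\langle t\rangle\theta^n\qquad(|t|\ge t_0).\tag9$$

The constants, and the range of $t_0$, do not depend on $q,x,\varphi$.

*Proof.* We first prove (9) together with

$$|\chi_{n+1}(t)-e^{\Lambda(t)}\chi_n(t)|\le C\theta^n\qquad(|t|\le t_1).\tag{10}$$

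We may assume $n\ge3$.

*Step 1: coefficients.* Put $F_n(t;y,u)=\mathbb E\,\mathrm e_t(yG_nu)$. Rescaling $u$ multiplies $F_n$ by a unimodular number independent of $n$, so assume $\|u\|=1$. Let $k=\lfloor n/2\rfloor$ and $M\sim\mu^{*k}$, and define
$$f(x')=\mathbb E\big[\mathrm e_t(yu_M/\|u_M\|)\,e^{it\psi(M,x')}\big].$$
By (6), $\|f\|_{(t)}\le1$.

Apply (3), with $A=y$, to the product of the last $k$ factors, conditionally on the others. For $n'\in\{n,n+1\}$ we get

$$F_{n'}(t;y,u)=P_t^{n'-k}f(u)+O(\langle t\rangle\theta^k).\tag{11}$$

By Propositions 6 and 9, $F_n$ satisfies (9) and (10), uniformly in $y,u$.

*Step 2: gauges.* Let $k=\lfloor n/3\rfloor$, and let $M,M'\sim\mu^{*k}$ be independent. By Proposition 5, (3) and (7), for $n'\in\{n,n+1\}$,

$$\chi_{n'}(t)=\mathbb E\big[\varphi(u_M)\,\mathrm e_t(q(u_Mw_{M'}))\,F_{n'-2k}(t;w_M,u_{M'})\big]+O(\langle t\rangle\theta^k).\tag{12}$$

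The weight in front of $F_{n'-2k}$ has modulus at most $1$ and is the same for both values of $n'$. So $\chi_n$ inherits (9) and (10) from Step 1.

*Step 3: the amplitude.* With $\theta$ as in (10), choose $b>0$ such that $e^{2b}\theta^{1/r}<1$. Let $t_0\le t_1$ be so small that $|\Lambda|\le b$ on $[-t_0,t_0]$. On this interval put $H_n=e^{-n\Lambda}\chi_n$. By (10) and (7),
$$\|H_{n+1}-H_n\|_\infty\le Ce^{bn}\theta^n,\qquad\|H_n\|_{C^r}\le Cn^re^{bn}.$$
The interpolation inequality $\|h\|_{C^{r-1}}\le C\|h\|_\infty^{1/r}\|h\|_{C^r}^{1-1/r}$ gives
$$\|H_{n+1}-H_n\|_{C^{r-1}}\le Cn^re^{bn}\theta^{n/r}.$$
This is summable, so $H_n$ converges in $C^{r-1}$ to a function $H$ of bounded norm. Moreover $|\chi_n-e^{n\Lambda}H|\le Ce^{2bn}\theta^n$, which proves (8). Finally, $H(0)=\lim P_0^n\varphi(x)=\nu(\varphi)$. ∎

We define $h_j=i^{-j}H^{(j)}(0)$. These numbers are linear in $\varphi$. Convergence in $C^1$ gives

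$$h_1=\lim_{n\to\infty}\mathbb E\big[\varphi(G_nx)(Z_n-n\lambda_1)\big].\tag{13}$$

## 6. Proof of the Theorem

By linearity we may assume $\varphi\ge0$ and $\|\varphi\|_\gamma\le1$. By (7) we may replace $\log q(G_n)$ by $Z_n$. Put
$$Y_n=\frac{Z_n-n\lambda_1}{\sigma\sqrt n},\qquad\pi_n(I)=\mathbb E[\varphi(G_nx);\,Y_n\in I].$$
With $t=s/(\sigma\sqrt n)$, the Fourier transforms of $\pi_n$ and $E_n$ are
$$\widehat\pi_n(s)=e^{-in\lambda_1t}\chi_n(t),\qquad\widehat E_n(s)=e^{-s^2/2}\sum_{j=0}^{r-2}n^{-j/2}Q_j(is).$$

**Low frequencies.** Let $\Lambda_r$ be the Taylor polynomial in Proposition 6. Write $|\Lambda(t)-\Lambda_r(t)|=\omega(t)|t|^p$, where $\omega$ is bounded and tends to $0$ at $0$. Fix $t_0$ so small that Proposition 10 holds and that $\operatorname{Re}\Lambda$ and $\operatorname{Re}\Lambda_r$ are at most $-\sigma^2t^2/4$ on $[-t_0,t_0]$.

For $|t|\le t_0$, start from (8) and make three replacements.

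1. Replace $\Lambda$ by $\Lambda_r$. The error is at most $Cn\,\omega(t)|t|^pe^{-s^2/4}$.

2. Replace $H$ by its Taylor polynomial of degree $r-2$. The error is at most $C|t|^{r-1}e^{-s^2/4}$.

3. What remains is $e^{-s^2/2}$ times the left side of (1), at $\xi=is$ and $z=n^{-1/2}$. Replace it by its Taylor polynomial of degree $r-2$ in $z$, which is $\widehat E_n(s)$. For $0\le z\le n^{-1/2}$ the total exponent has real part at most $-s^2/4$, and each $z$-derivative brings at least one factor $s$. So the error is at most $Cn^{-(r-1)/2}|s|(1+|s|)^Ce^{-s^2/4}$.

Therefore, for $|s|\le\sigma t_0\sqrt n$,

$$|\widehat\pi_n(s)-\widehat E_n(s)|\le\frac{C|s|(1+|s|)^Ce^{-s^2/4}}{n^{(p-2)/2}}\Big(\omega(t)+n^{-(r+1-p)/2}\Big)+C\theta^n.\tag{14}$$

**High frequencies.** Put $T=e^{\sqrt n}$. By (9) and the Gaussian decay of $\widehat E_n$,

$$|\widehat\pi_n(s)|+|\widehat E_n(s)|\le Ce^{-c\sqrt n}\qquad(\sigma t_0\sqrt n\le|s|\le T).\tag{15}$$

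**Smoothing.** Suppose first that $|I|\le2n$. The functions in (F4) satisfy
$$|\widehat{S^\pm}(s)|\le W(s):=\min(|I|,2/|s|)+2\pi/T.$$
The measure $\pi_n$ is positive and $E_n$ is uniformly bounded. So Fourier inversion gives
$$\Big|\pi_n(I)-\int_IE_n\Big|\le\frac CT+\int_{-T}^TW(s)\,|\widehat\pi_n(s)-\widehat E_n(s)|\,ds.$$

Since $\int_{-T}^TW\le C\sqrt n$, the range (15) and the term $C\theta^n$ in (14) contribute $O(e^{-c\sqrt n})$. For the main term of (14), use
$$|s|\min(|I|,2/|s|)\le(2+|s|)\min(1,|I|).$$
By dominated convergence and $r+1>p$, its contribution is at most
$$\delta_nn^{-(p-2)/2}\min(1,|I|)+C/T,$$
where $\delta_n\to0$ depends only on $\mu,p,\gamma$. This proves the Theorem when $|I|\le2n$.

If $|I|>2n$, apply this to $I\cap[-n,n]$. By (7), $\mathbb P(|Y_n|>n)\le Cn^{-p/2}$. The same bound holds for $\int_{|a|>n}|E_n|$. Both are $o(n^{-(p-2)/2})$, which completes the proof. ∎

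Parts 1 and 2 of the Corollary follow by taking $I=(-\infty,a]$, since
$$Q_0=\nu(\varphi),\qquad Q_1(\xi)=\frac{h_1\xi}{\sigma}+\frac{\nu(\varphi)\kappa_3\xi^3}{6\sigma^3}.$$
Part 3 follows by taking $|I|=b/(\sigma\sqrt n)$.

## 7. The constants, and sharpness

### Coefficients

Let $q(B)=|yBx|$ with $x,y$ unit vectors. We claim that
$$h_1=\lim_{n\to\infty}\mathbb E\big[\varphi(G_nx)(\psi(G_n,x)-n\lambda_1)\big]+\int\varphi(u)\log\frac{|yu|}{\|u\|}\,\nu(du).$$
This is the constant $b_\varphi(x)+d_\varphi(y)$ of [XGL].

The limit exists by (13), applied to the gauge $B\mapsto\|Bx\|$. Put $U_n=\psi(G_n,x)-Z_n\in[0,2L_n+C_0]$. We have $U_n\le-\log(|yG_nx|/\|G_nx\|)$, and equality holds with probability tending to $1$. The direction of $G_nx$ converges in law to $\nu$, which gives no mass to $\ker y$. By (13), it remains to show that $(U_n)$ is uniformly integrable.

Apply Lemma 2 to the last $k\le n$ factors. With probability at least $1-C\theta^k$, we get $U_n\le2(L_n-L_{n-k})+C$. For $k=n$ this bound always holds. Taking $k=\min(n,\lceil C\log a\rceil)$ and using Chebyshev's inequality gives
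$$\sup_n\mathbb P(U_n>a)\le Ca^{-2}\log^2a\qquad(a\ge2).$$
This proves the claim.

### Spectral radius

For $q=\rho$ and $\varphi=1$, we have $h_j=0$ for all $j\ge1$. So $\log\rho(G_n)$ has exactly the classical Edgeworth expansion with cumulants $\kappa_j$.

To see this, take $t$ small and omit it from the notation. Since $\Pi_t$ has rank one, (11) gives
$$F_k(y,x)F_k(w,u)=F_k(y,u)F_k(w,x)+O(\theta^k).$$
We also have $\rho(u_Mw_{M'})=|w_{M'}u_M|$. Let $K',K''\sim\mu^{*k}$ be independent of each other and of $M,M'$. By (12), and then Lemma 4 applied twice,
$$\chi_{3k}\,F_k(y,x)=\mathbb E\,\mathrm e_t\big(yK'\widehat{M'}\widehat MK''x\big)+O(\theta^k)=F_{4k}(y,x)+O(\theta^k).$$
Multiply by $e^{-4k\Lambda(t)}$ and let $k\to\infty$. Near $t=0$ we obtain $HH^{y,x}=H^{y,x}$, where $H^{y,x}$ is the amplitude of the coefficient $yG_nx$. Since $H^{y,x}(0)=1$, it follows that $H\equiv1$ near $0$.

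### The moment exponent is sharp

Let $2<p'<p$. Take $g_j=e^{\xi_j}g_j'$, where the $g_j'$ have a finitely supported, strongly irreducible and proximal law. Let the $\xi_j$ be i.i.d., independent of the $g_j'$, with $\mathbb P(\xi_j>a)=a^{-p'}$ for $a\ge1$. All moments of order less than $p'$ are finite.

The variable $\log\|G_nx\|-n\lambda_1-\xi_j$ is independent of $\xi_j$, and its law does not depend on $j\le n$. By (F3), it exceeds $-\sigma\sqrt n\log n$ with probability tending to $1$. Intersect this event with $\{\xi_j>2\sigma\sqrt n\log n\}$ and apply Bonferroni's inequality over $j$. This gives
$$\mathbb P\big(\log\|G_nx\|-n\lambda_1>\sigma\sqrt n\log n\big)\ge c\,n^{-(p'-2)/2}(\log n)^{-p'}.$$
On the other hand, $\int_{\log n}^\infty|E_n|$ decays faster than any power of $n$. So for $p>2$, no moment of order less than $p$ implies the conclusion of the Theorem.
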